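\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{problem*}{Problem}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\V{\mathcal{V}}
\def\RR{\mathcal{R}}
\def\MM{\mathcal{M}}
\def\fa{\mathfrak{a}}
\def\vA{\mathsf{A}}
\def\vB{\mathsf{B}}
\def\vC{\mathsf{C}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[Triangles and finitely many eigenvalues]{The inverse spectral problem for triangles\\ with a fixed number of eigenvalues}
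\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $N$ such that two Euclidean triangles with the same first $N$ Dirichlet eigenvalues are congruent. In the 1989 theorem of Chang and DeTurck the number of eigenvalues depends on the triangle, and it was not known whether it stays bounded when the triangle collapses. We also obtain a H\"older stability estimate for all triangles, with a constant inversely proportional to the smallest angle. The proof passes from full data to finitely many measurements for the limit problems of thin triangles: an Airy operator on the line, an Airy barrier, and a half-strip with a slanted end.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and aim}
Let $T\subseteq\R^2$ be a triangle and let $\lambda_1(T)<\lambda_2(T)\le\lambda_3(T)\le\cdots$ be the eigenvalues of its Dirichlet Laplacian. The inverse spectral problem asks to recover $T$ from these numbers. The whole sequence determines $T$ among all triangles. This was proved by Durso \cite{Du} with the wave trace, and later by Grieser and Maronna \cite{GM} with the heat trace.

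Both proofs rely on high-energy asymptotics. However, a triangle has three degrees of freedom, and only finitely many frequencies can be observed. The purpose of this work is to give a positive answer to the following question.

\begin{problem*}
Is there a number $N$, the same for all triangles, such that $\lambda_1(T),\dots,\lambda_N(T)$ determine $T$ up to congruence?
\end{problem*}

\subsection{Finitely many eigenvalues and previous work}
The closest result is due to Chang and DeTurck \cite{CD}. They showed that the first $N(T)$ eigenvalues suffice, where $N(T)$ depends on $\lambda_1(T)$ and $\lambda_2(T)$. This gives no control on thin triangles, and the uniform boundedness of $N(T)$ is recorded as open in \cite[Section~1]{GO}; see \cite[Section~1.2]{LZ} for a recent account. Antunes and Freitas \cite{AF} conjectured on numerical grounds that $N=3$ works (see also \cite[Conjecture~6.46]{LS}), while G\'omez-Serrano and Orriols \cite{GO} proved that $\lambda_1,\lambda_2,\lambda_4$ are not enough. Related results hold for hyperbolic surfaces with a lower bound on the injectivity radius \cite{BC} and for ellipses \cite{LZ}.

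The eigenvalues of thin triangles have been studied in detail \cite{Fr,FS,HJ,DR,OB,EL}: at leading order they are governed by an Airy operator. There are two obstacles to deducing uniqueness from such expansions. First, two competing triangles may be closer to each other than any power of their angles, so that their difference is lost in the remainder. Second, when the smallest angle is much smaller than the other two, the shape of the blunt end is invisible at leading order, and its main effect can be compensated by changing the size and the smallest angle.

\subsection{Main results}
In Section~\ref{sec:main} we state the main theorem, a H\"older stability estimate from a fixed number of eigenvalues that is valid for all pairs of triangles. It solves the problem above. The number $N$ is not explicit, and the conjecture that $N=3$ remains open.

In Section~\ref{sec:airy} we treat the Airy limit. We show that the convergence extends to complex values of the parameters, and that the full spectrum of the limit determines these parameters, also at the linearized level.

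In Section~\ref{sec:radius} we deal with the second obstacle. We write an exact equation for the eigenvalues, in which the triangle appears as a circular sector whose radius depends holomorphically on the energy. We then show that a change of the blunt end alters this dependence in a way that no change of size or aperture can imitate.

The theorem is proved in Section~\ref{sec:proof}, and Section~\ref{sec:conclusion} lists some remaining questions. Appendix~\ref{sec:app} contains the known case of triangles that do not degenerate.

\subsection{Connections with inverse problems with finite measurements}
The guiding idea comes from Alberti and Santacesaria \cite{AS}. If the unknown is finite-dimensional and the full data determine it in a Lipschitz stable way, then by compactness finitely many measurements control every direction of the linearized problem, and the remaining error can be absorbed. Their theorem concerns a compact set of unknowns, as does the H\"older version in \cite{Ca}; see \cite{APSS} for random measurements of analytic forward maps. In our problem the difficulty is precisely the lack of compactness. We therefore apply the idea to renormalized limits of the forward map, for which the full data can be analyzed at high energy.

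\section{Uniform stability estimate}\label{sec:main}

\subsection{The inverse problem}
We denote the vertices of a triangle $T$ by $\vA,\vB,\vC$, the corresponding angles by $\alpha\le\beta\le\gamma$, the side lengths by $l_1\le l_2\le l_3$, and the length of the altitude from $\vC$ by $h$. Primes refer to a second triangle $T'$. The quantity
\[
d(T,T')=\frac{\max_i|l_i-l_i'|}{\max(l_3,l_3')}\in[0,1]
\]
vanishes if and only if $T$ and $T'$ are congruent. We write
\[
e_m(y)=\sqrt{2/\pi}\,\sin my,\qquad \E_U(u)=\int_U\bigl(|\nabla u|^2-|u|^2\bigr).
\]
The \emph{first mode} of a function $u$ on a portion of the strip $\R\times(0,\pi)$ is $u_1(x)=\int_0^\pi u(x,y)e_1(y)\,dy$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Stability on compact sets}
We identify a triangle with the triple of its side lengths. The uniqueness part of the next statement is due to Chang and DeTurck \cite{CD}, and the estimate follows from it by the \L ojasiewicz inequality, in the spirit of \cite{Ca}. A proof is included in Appendix~\ref{sec:app}.

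\begin{proposition}\label{prop:compact}
For every compact set $\mathcal K$ of nondegenerate triangles there exist $N,M\in\N$ and $C>0$ such that
\[
d(T,T')^M\le C\max_{k\le N}|\lambda_k(T)-\lambda_k(T')|,\qquad T,T'\in\mathcal K.
\]
\end{proposition}

\subsection{Stability for all triangles}
The main result removes the compactness assumption.

\begin{theorem}\label{theo:main}
There exist absolute constants $N,M\in\N$ and $C>0$ such that for all triangles $T$ and $T'$
\begin{equation}\label{eq:main}
d(T,T')\le\frac{C}{\min(\alpha,\alpha')}\,\max_{k\le N}\left|\log\frac{\lambda_k(T)}{\lambda_k(T')}\right|^{1/M}.
\end{equation}
\end{theorem}

\begin{remark}
Some dependence on the angles in \eqref{eq:main} is necessary. Take two isosceles triangles of height $\pi$ with bases $l$ and $2l$. As $l\to+\infty$ their distance tends to $1/2$, while each of their eigenvalues tends to $1$ by Proposition~\ref{prop:leading} below.
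\end{remark}

\begin{corollary}
There exists $N\in\N$ such that any two triangles with the same first $N$ Dirichlet eigenvalues are congruent.
\end{corollary}

\subsection{From full data to finitely many measurements}
We use the compactness and absorption argument of \cite[Theorem~2]{AS} in the following elementary form, in which the measurements may vary along a sequence.

\begin{lemma}\label{lem:finite}
Let $q_k$, $k\ge1$, be linear functionals on $\C^3$ with $\bigcap_k\ker q_k=\{0\}$. Let $w_n\in\C^3$ and $y_{n,k}\in\C$ be such that, for every fixed $k$,
\[
y_{n,k}=q_k(w_n)+o(|w_n|)\quad\text{as }n\to+\infty.
\]
Then there exist $N$ and $C$ such that $|w_n|\le 2C\max_{k\le N}|y_{n,k}|$ for all large $n$.
\end{lemma}

\begin{proof}
The open sets $\{q_k\ne0\}$ cover the unit sphere, so there are $N$ and $C$ with $|w|\le C\max_{k\le N}|q_k(w)|$ for all $w$. For large $n$ the first $N$ errors are at most $|w_n|/(2C)$, and can be absorbed in the left hand side.
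\end{proof}

\section{Thin triangles and the Airy model}\label{sec:airy}

\subsection{Leading order asymptotics}
This subsection is a version of the dimension reduction in \cite{FS,DR,OB}, with the uniformity that we need. For $\tau>0$ set
\[
\Omega_\tau=\{x>0,\ 0<y<b(x)\},\qquad b(x)=\pi-\tau x,\qquad \delta=(2\tau/\pi)^{1/3},
\]
and let $\mathsf e_x(y)=\sqrt{2/b(x)}\,\sin(\pi y/b(x))$.

\begin{lemma}\label{lem:reduction}
The following holds for small $\tau$.
\begin{enumerate}[(i)]
\item Let $u\in H^1(\Omega_\tau)$ vanish on the two non-vertical sides. Write $u=\phi(x)\mathsf e_x(y)+v$, with $v(x,\cdot)\perp\mathsf e_x$, and extend $\phi$ by zero. Then
\[
\E_{\Omega_\tau}(u)\ge\frac1{1+\tau}\int_0^\infty\bigl(|\phi'|^2+\delta^3x|\phi|^2\bigr)\,dx+\|v\|_{L^2}^2.
\]
\item Fix $f\in H^1(0,\infty)$ with bounded support and let $u=f(\delta x)\mathsf e_x(y)$. Then, as $\tau\to0$,
\[
\|u\|_{L^2}^2=\delta^{-1}\|f\|_{L^2}^2,\qquad \E_{\Omega_\tau}(u)=\delta\int_0^\infty\bigl(|f'|^2+\xi|f|^2\bigr)\,d\xi+o(\delta).
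\]
\end{enumerate}
\end{lemma}

\begin{proof}
Norms and scalar products are taken on a vertical section. We have $\partial_x\mathsf e_x\perp\mathsf e_x$ and $\|\partial_x\mathsf e_x\|=c_0\tau/b$, with $c_0$ absolute. In (i) we may assume by density that $u$ is smooth and vanishes near the non-vertical sides. From $\phi'=\langle u_x,\mathsf e_x\rangle+\langle v,\partial_x\mathsf e_x\rangle$ we get
\[
\|u_x\|^2\ge(1+\tau)^{-1}|\phi'|^2-c_0^2\tau b^{-2}\|v\|^2.
\]
Since $\pi^2b^{-2}-1\ge\delta^3x$, we also have
\[
\|u_y\|^2-\|u\|^2\ge\delta^3x|\phi|^2+3\pi^2b^{-2}\|v\|^2.
\]
Adding and integrating gives (i) when $c_0^2\tau\le2\pi^2$. In (ii), with $\phi=f(\delta\,\cdot)$, the energy equals $\int|\phi'|^2+\bigl((\pi^2+c_0^2\tau^2)b^{-2}-1\bigr)|\phi|^2$, and the potential is $\delta^3x+O(\delta^4)$ on the support of $\phi$.
\end{proof}

For $P\ge0$ and $Q>0$ let $\mu_1(P,Q)<\mu_2(P,Q)<\cdots$ be the eigenvalues of the form
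\[
\int_\R|f'|^2+\Bigl(\frac{\xi_+}{P}+\frac{\xi_-}{Q}\Bigr)|f|^2\,d\xi,\qquad \xi_\pm=\max(\pm\xi,0).
\]
For $P=0$ this means the Dirichlet problem on $(-\infty,0)$. The eigenvalues are simple. They are continuous in $(P,Q)$, at $P=0$ by monotone convergence of forms. The numbers $\zeta_k=\mu_k(0,1)$ are the zeros of $\Ai(-\,\cdot)$.

Let $T(\epsilon;P,Q)$ be the triangle with vertices $(-2Q\epsilon^{-3},0)$, $(2P\epsilon^{-3},0)$ and $(0,\pi)$, and set
\[
m_k(\epsilon;P,Q)=\epsilon^{-2}\bigl(\lambda_k(T(\epsilon;P,Q))-1\bigr).
\]
Every triangle is similar to $T(\epsilon;\rho,1)$, where
\begin{equation}\label{eq:epsrho}
\epsilon=\Bigl(\frac{2\tan\alpha}{\pi}\Bigr)^{1/3},\qquad\rho=\frac{\tan\alpha}{\tan\beta}\in(0,1].
\end{equation}

\begin{proposition}\label{prop:leading}
If $\epsilon_n\to0$ and $(P_n,Q_n)\to(P,Q)$ with $P\ge0$ and $Q>0$, then $m_k(\epsilon_n;P_n,Q_n)\to\mu_k(P,Q)$ for every $k$. In particular, if $T_n$ are triangles with $\alpha_n\to0$ and $\rho_n\to\rho_*\in[0,1]$, then
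\begin{equation}\label{eq:leading}
\lambda_k(T_n)=(\pi/h_n)^2\bigl(1+\epsilon_n^2(\mu_k(\rho_*,1)+o(1))\bigr).
\end{equation}
\end{proposition}

\begin{proof}
First fix $P,Q>0$ and apply Lemma~\ref{lem:reduction} on both sides of the altitude, where $\delta^3$ equals $\epsilon^3/P$ and $\epsilon^3/Q$. The two functions $\phi$ agree at $x=0$. By the min--max principle, (i) gives $\lambda_k-1\ge\min\{(1+o(1))\epsilon^2\mu_k,1\}$, and (ii) gives $\limsup m_k\le\mu_k$. The upper bound also holds for $P=0$. The general case follows because $m_k$ is nonincreasing in $P$ and $Q$, by domain monotonicity, and $\mu_k$ is continuous.
\end{proof}

\subsection{Complex parameters}
In order to compare arbitrarily close triangles we need convergence of the derivatives with respect to the parameters.

\begin{lemma}\label{lem:holo}
Fix $P_0,Q_0>0$ and $k\ge1$. There is a complex neighbourhood of $(P_0,Q_0)$ to which $\mu_k$ and, for small $\epsilon$, $m_k(\epsilon;\cdot)$ extend holomorphically, and on which $m_k(\epsilon;\cdot)\to\mu_k$ uniformly as $\epsilon\to0$.
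\end{lemma}

\begin{proof}
Let $T_\pm$ be the parts of $T_0=T(\epsilon;P_0,Q_0)$ where $\pm x>0$. Stretching them horizontally by $p_+=P/P_0$ and $p_-=Q/Q_0$, we see that the $m_j(\epsilon;P,Q)$ are the eigenvalues of the form
\[
\epsilon^{-2}\sum_\pm\Bigl(p_\pm^{-1}\int_{T_\pm}|u_x|^2+p_\pm\int_{T_\pm}\bigl(|u_y|^2-|u|^2\bigr)\Bigr)
\quad\text{relative to}\quad\sum_\pm p_\pm\int_{T_\pm}|u|^2.
\]
All these integrals are nonnegative, as the vertical sections have length at most $\pi$. Let $\mathbf A$ and $\mathbf B$ represent the two forms on $H^1_0(T_0)$ with the squared norm $\epsilon^{-2}\E_{T_0}$, and let $\mathbf B_0$ be the value of $\mathbf B$ at $p_\pm=1$. For complex $p_\pm$ with $|p_\pm-1|\le r$ and $r$ small, we have $\|\mathbf A-I\|\le Cr$ and $\|\mathbf B-\mathbf B_0\|\le Cr\|\mathbf B_0\|$. Since $\|\mathbf B_0\|=1/m_1(\epsilon;P_0,Q_0)$ is bounded, we obtain $\|\mathbf A^{-1}\mathbf B-\mathbf B_0\|\le Cr$ uniformly in $\epsilon$.

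By Proposition~\ref{prop:leading}, the eigenvalue $1/m_k(\epsilon;P_0,Q_0)$ of the self-adjoint operator $\mathbf B_0$ is simple and uniformly separated from the rest of its spectrum. Hence, for some $r$ independent of $\epsilon$, the holomorphic family $\mathbf A^{-1}\mathbf B$ has exactly one eigenvalue in a fixed small disc around $1/\mu_k(P_0,Q_0)$, and this eigenvalue is holomorphic in $(P,Q)$. For real parameters it equals $1/m_k(\epsilon;P,Q)$, because by the min--max principle $m_k$ changes by a factor $1+O(r)$. The extensions of $m_k$ are thus uniformly bounded and converge at real points. Vitali's theorem concludes the proof.
\end{proof}

The functions $m_k$ and $\mu_k$ are symmetric in $(P,Q)$, so their linearizations have a common kernel when $P=Q$. We therefore use the coordinates
\[
S=P+Q,\qquad\Pi=PQ.
\]
A holomorphic function near $(P_0,Q_0)$, symmetric in the case $P_0=Q_0$, is a holomorphic function of $(S,\Pi)$. The new neighbourhood depends only on the old one, so uniform bounds and uniform convergence are preserved.

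\subsection{The Airy model with full data}
A dilation of the triangle acts on the model as a shift of the spectrum, which we include as a third unknown $a$.

\begin{lemma}\label{lem:airy}\leavevmode
\begin{enumerate}[(i)]
\item Let $P,P'\ge0$, $Q,Q'>0$ and $a\in\R$. If $\mu_k(P,Q)=a+\mu_k(P',Q')$ for all $k$, then $a=0$ and $\{P,Q\}=\{P',Q'\}$.
\item At a point with $a=0$ and $P,Q>0$, the differentials of the functions $(a,S,\Pi)\mapsto a+\mu_k$, $k\ge1$, have trivial common kernel in $\C^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p=P^{1/3}$, $q=Q^{1/3}$ and
\[
D(z;P,Q)=q\Ai'(p^2z)\Ai(q^2z)+p\Ai(p^2z)\Ai'(q^2z).
\]
This is an entire function of order $3/2$, whose zeros are simple and are exactly the numbers $-\mu_k$. For $P=0$ this is clear. For $P>0$, $D$ is a multiple of the Wronskian of the decaying solutions $\Ai(\xi/p+p^2z)$ and $\Ai(-\xi/q+q^2z)$, and its derivative at a zero is a nonzero multiple of the squared norm of the eigenfunction.

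Uniformly in closed subsectors of $|\arg w|<\pi$ we have \cite[\S9.7]{DLMF}
\begin{equation}\label{eq:airyasy}
\begin{aligned}
\Ai(w)&=\tfrac{1}{2\sqrt\pi}\,w^{-1/4}e^{-\frac23w^{3/2}}\bigl(1-\tfrac5{48}w^{-3/2}+O(w^{-3})\bigr),\\
\Ai'(w)&=-\tfrac{1}{2\sqrt\pi}\,w^{1/4}e^{-\frac23w^{3/2}}\bigl(1+\tfrac7{48}w^{-3/2}+O(w^{-3})\bigr).
\end{aligned}
\end{equation}
For $P,Q>0$ and $|\arg z|\le3\pi/4$ this yields
\begin{equation}\label{eq:logD}
\log(-D(z+a))=-\frac23S(z+a)^{3/2}+\log\frac{\Pi^{1/6}}{2\pi}+\frac{S}{48\,\Pi}(z+a)^{-3/2}+O(|z|^{-3}),
\end{equation}
uniformly for $(a,S,\Pi)$ in a small complex neighbourhood of the given values. For $P=0$ we have instead $\log(-D(z))=-\frac23Sz^{3/2}-\frac14\log z+O(1)$.

\textit{Proof of (i).} By Hadamard's theorem, $D(z;P,Q)=e^{c_0+c_1z}D(z+a;P',Q')$. Let $z\to+\infty$. The terms in $z^{3/2}$, $z$ and $z^{1/2}$ give in turn $S=S'$, $c_1=0$ and $a=0$. The term in $\log z$ shows that $P=0$ if and only if $P'=0$. If both are positive, the term in $z^{-3/2}$ gives $\Pi=\Pi'$. So $(S,\Pi)=(S',\Pi')$ in all cases.

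\textit{Proof of (ii).} Let a dot denote the derivative in a direction $(\dot a,\dot S,\dot\Pi)$ of the common kernel. The zeros $-a-\mu_k$ of $D(z+a)$ are stationary in this direction, so $\dot D$ vanishes at all of them. Thus $\dot D/D$ is entire, of order at most $3/2$. By \eqref{eq:logD} and Cauchy's estimates, for $|\arg z|\le3\pi/4$,
\[
\frac{\dot D}{D}=-\frac23\dot Sz^{3/2}-S\dot az^{1/2}+\frac{\dot\Pi}{6\Pi}+\frac{\dot S\Pi-S\dot\Pi}{48\,\Pi^2}z^{-3/2}+O(|z|^{-5/2}).
\]
The remaining sector has opening $\pi/2$, so the Phragm\'en--Lindel\"of principle shows that $\dot D/D$ has polynomial growth. It is therefore a polynomial, and the coefficients of the fractional powers vanish. This gives $\dot S=\dot a=\dot\Pi=0$.
\end{proof}

\section{The effective radius}\label{sec:radius}

We now turn to the case $\rho\to0$, in which the Airy model does not see $\beta$. Throughout, $t=\alpha/\pi$.

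\subsection{Zeros of Bessel functions}
Let $j_{\nu,k}$ be the $k$-th positive zero of $J_\nu$ and set $s_k(t)=2\log(t\,j_{1/t,k})$. The expansion $j_{\nu,k}=\nu+2^{-1/3}\zeta_k\nu^{1/3}+O(\nu^{-1/3})$, valid for fixed $k$ \cite[\S10.21]{DLMF}, gives
\begin{equation}\label{eq:sk}
s_k(t)=(2t)^{2/3}(\zeta_k+o(1)),\qquad t\to0.
\end{equation}
Watson's formula \cite[\S15.6]{Wa} states that
\[
\frac{dj_{\nu,k}}{d\nu}=2j_{\nu,k}\int_0^\infty K_0(2j_{\nu,k}\sinh u)\,e^{-2\nu u}\,du,\qquad\nu>0.
\]
Hence all the $s_k$ solve \emph{the same} differential equation
\begin{equation}\label{eq:watson}
t\frac{ds_k}{dt}=2\bigl(1-I_t(s_k)\bigr),\qquad I_t(s)=\int_0^\infty K_0\Bigl(e^{s/2}\,\frac2t\sinh\frac{tv}2\Bigr)e^{-v}\,dv,
\end{equation}
and $I_t$ is holomorphic for $|s|\le1$. Since $wK_0'(w)$ is bounded for $|\arg w|\le1/2$, and $0\le\log(x^{-1}\sinh x)\le x^2/6$, we have $I_t=I_0+O(t^2)$ uniformly for $|s|\le1$, where $I_0(s)=\int_0^\infty K_0(e^{s/2}v)e^{-v}dv$. Using $K_0(w)=\int_0^\infty e^{-w\cosh u}du$, we find
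\begin{equation}\label{eq:I0}
I_0(s)=\int_0^\infty\frac{du}{1+e^{s/2}\cosh u}=\frac{\artanh\kappa}{\kappa}=1-\frac s3+O(s^2),\qquad\kappa^2=1-e^s.
\end{equation}

\subsection{An exact equation for the eigenvalues}
Fix a reference length $R>0$. We write the polar radius centred at $\vA$ as $Re^{tx}$, and the polar angle, measured from $\vA\vB$, as $ty$. These coordinates are conformal, and the equation $-\Delta u=\lambda u$ becomes
\[
-\Delta u=e^{s+2tx}u,\qquad s=\log(t^2R^2\lambda).
\]
Choose $x_0$ such that the closed sector $\{x\le x_0,\ 0\le y\le\pi\}$ does not meet $\vB\vC$. The arc $x=x_0$ divides $T$ into a sector, which we identify with $\Sigma=(-\infty,x_0)\times(0,\pi)$, and an end $T^e$.

Let $\V$ be the space of functions $u$ that belong to $H^1(\Sigma)$ and to $H^1(T^e)$, vanish on $\partial T$, have zero first mode in $\Sigma$, and satisfy $u(x_0^+,\cdot)-u(x_0^-,\cdot)=[u]\,e_1$ for some number $[u]$. Define
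\[
\fa(u,v)=\int_\Sigma\bigl(\nabla u\cdot\nabla\bar v-e^{s+2tx}u\bar v\bigr)\,dx\,dy+\int_{T^e}\bigl(\nabla u\cdot\nabla\bar v-\lambda u\bar v\bigr),\qquad u,v\in\V.
\]
If $\fa$ is coercive, let $w\in\V$ solve $\fa(w,v)=\overline{[v]}$ for all $v\in\V$, set $g=[w]$, and let $\psi$ be the entire function defined by
\begin{equation}\label{eq:psi}
\psi''=(1-e^{s+2tx})\psi,\qquad\psi(x_0)=g,\qquad\psi'(x_0)=-1.
\end{equation}

\begin{lemma}\label{lem:secular}
Suppose that $\lambda$ is an eigenvalue of $T$, that $\fa$ is coercive, and that $\ell$ is a real zero of $\psi$. Then $s+2t\ell=s_j(t)$ for some $j\ge1$.
\end{lemma}

In other words, $\lambda$ is an eigenvalue of the sector of aperture $\alpha$ and radius $Re^{t\ell}$. The number $\ell$ is an energy-dependent analogue of the end corrections that are familiar for long domains; see, e.g., \cite{GJ}.

\begin{proof}
Let $u$ be an eigenfunction, and let $\tilde u\in\V$ be obtained by subtracting $u_1e_1$ in $\Sigma$, so that $[\tilde u]=u_1(x_0)$. Integration by parts on both sides of the arc gives $\fa(\tilde u,v)=-u_1'(x_0)\overline{[v]}$ for $v\in\V$. Hence $\tilde u=-u_1'(x_0)w$ and $u_1(x_0)=-g\,u_1'(x_0)$. Since $u_1$ solves the equation in \eqref{eq:psi}, we get $u_1=-u_1'(x_0)\psi$. Here $u_1'(x_0)\ne0$, for otherwise $u=0$. Thus $\psi$ is bounded as $x\to-\infty$, and so it is a nonzero multiple of $J_{1/t}(t^{-1}e^{s/2+tx})$. The claim follows.
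\end{proof}

\subsection{Two limit problems with full data}
The limit of $\ell$ as $t\to0$ depends on whether $\beta$ tends to zero. If it does, the relevant function is
\[
\Lambda_0(z)=\frac{\arctan(\sqrt z\,G(z))}{\sqrt z},\qquad G(z)=-\frac{\Ai(-z)}{\Ai'(-z)},
\]
which is holomorphic near $z=0$.

\begin{lemma}\label{lem:barrier}
The function $\Lambda_0$ is not affine.
\end{lemma}

\begin{proof}
If $\Lambda_0(z)=c_0+c_1z$, then $c_0=G(0)\neq0$, and by analytic continuation $\kappa G(-\kappa^2)=\tanh(c_0\kappa-c_1\kappa^3)$ for all $\kappa>0$. As $\kappa\to+\infty$ the right hand side tends to $\pm1$ exponentially fast. By \eqref{eq:airyasy}, the left hand side is $1-\frac14\kappa^{-3}+O(\kappa^{-6})$, a contradiction.
\end{proof}

If $\beta$ stays away from zero, the limit is a scattering problem in the half-strip
\[
\Omega^\sigma=\{0<y<\pi,\ x<-\sigma\tilde y\},\qquad\tilde y=y-\pi/2,\quad\sigma\in\R.
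\]
Let $\Gamma$ be its slanted side and $\mathcal S=\R\times(0,\pi)$. For $\kappa>0$ the energy $\E^\kappa_U(w)=\E_U(w)+\kappa^2\|w\|^2_{L^2(U)}$ is coercive on $H^1_0(\mathcal S)$ when $U=\mathcal S$. Let $w$ minimize it among the functions in $H^1_0(\mathcal S)$ that are equal to $\varphi=e^{-\kappa x}e_1$ outside $\Omega^\sigma$. Then $u=\varphi-w$ solves $-\Delta u=(1-\kappa^2)u$ in $\Omega^\sigma$ and vanishes on the boundary. Its first mode is
\begin{equation}\label{eq:scattering}
u_1(x)=e^{-\kappa x}-\RR(\kappa,\sigma)e^{\kappa x},\qquad x<-\pi|\sigma|/2,
\end{equation}
for some number $\RR(\kappa,\sigma)$. Green's formula, with $n$ the outer normal of $\Omega^\sigma$, gives
\begin{equation}\label{eq:R}
2\kappa\RR=\int_\Gamma(\varphi\,\partial_nw-w\,\partial_n\varphi)=\E^\kappa_{\Omega^\sigma}(w)+\E^\kappa_{\mathcal S\setminus\Omega^\sigma}(\varphi)=\E^\kappa_{\mathcal S}(w)>0.
\end{equation}
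After the shear $x\mapsto x+\sigma\tilde y$, this is the minimum of a coercive problem on a fixed domain, with coefficients and data analytic in $(\kappa,\sigma)$. Hence $\RR$ is real analytic on $(0,\infty)\times\R$. It is even in $\sigma$ by reflection, and $\RR(\kappa,0)=1$. The only real zero of the right hand side of \eqref{eq:scattering} is
\[
\Lambda(s,\sigma)=-\frac{\log\RR(\kappa,\sigma)}{2\kappa},\qquad\kappa=\sqrt{1-e^s},\quad s<0.
\]

In the next lemma the functions $1$, $I_0$ and $H$ describe a change of size, of aperture and of the end of the triangle, respectively.

\begin{lemma}\label{lem:strip}
Let $\sigma\ge0$. Let $H$ be either $\Lambda(\cdot,\sigma')-\Lambda(\cdot,\sigma)$ for some $\sigma'>\sigma$, or the derivative of $\Lambda(\cdot,\sigma)$ with respect to $\sigma^2$. Then $1$, $I_0$ and $H$ are linearly independent on every interval $(-r,0)$.
\end{lemma}

\begin{proof}
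As a function of $\kappa$, $H$ is analytic on $(0,\infty)$. By \eqref{eq:I0}, $I_0$ is analytic on $(0,1)$ and blows up as $\kappa\to1$. So it suffices to show that $H$ is not constant on $(0,\infty)$.

For $\sigma>0$, substitute $x=\sigma(\xi-\pi/2)$ in \eqref{eq:R} and set $b=\kappa\sigma$. We obtain
\begin{equation}\label{eq:M}
\RR(\kappa,\sigma)=\frac{e^{\pi b}}{2b}\MM(b,\sigma),\qquad\MM(b,\sigma)=\min\int_{\mathcal S}w_\xi^2+b^2w^2+\sigma^2(w_y^2-w^2),
\end{equation}
where the minimum is over $w\in H^1_0(\mathcal S)$ with $w=e^{-b\xi}e_1$ for $\xi\ge\eta:=\pi-y$. Since $\int(w_y^2-w^2)\ge0$,
\begin{equation}\label{eq:M1}
\MM(b,\sigma)\le\MM(b,\sigma')\le(\sigma'/\sigma)^2\MM(b,\sigma),\qquad\sigma'\ge\sigma.
\end{equation}
Moreover, for fixed $\sigma>0$,
\begin{equation}\label{eq:M2}
c\,b^{-2}\le\MM(b,\sigma)\le Cb^{-2},\qquad b\ge1.
\end{equation}
Indeed, $\MM\ge b^2\int_{\{\xi\ge\eta\}}w^2=\frac b\pi\int_0^\pi e^{-2b\eta}\sin^2\eta\,d\eta$ gives the lower bound. For the upper bound take $w=e^{-b\eta-b|\xi-\eta|}e_1$, which satisfies $b|w|+|\nabla w|\le C(1+b\eta)e^{-b\eta-b|\xi-\eta|}$.

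Suppose now that $H$ is constant. There are four cases.

\textit{Difference, $\sigma=0$.} Then $\RR(\kappa,\sigma')$ is an exponential function of $\kappa$. But by \eqref{eq:M} and \eqref{eq:M2} it is comparable to $\kappa^{-3}e^{\pi\kappa\sigma'}$ for large $\kappa$.

\textit{Difference, $\sigma>0$.} Let $m=\sigma'/\sigma>1$. By \eqref{eq:M}, $\MM(mb,\sigma')=m\,e^{c_0b}\MM(b,\sigma)$ for some $c_0\in\R$, and \eqref{eq:M2} forces $c_0=0$. Then \eqref{eq:M1} gives $\MM(mb,\sigma)\ge m^{-1}\MM(b,\sigma)$. By iteration $\MM(m^j,\sigma)\ge c\,m^{-j}$ for all $j$, which contradicts \eqref{eq:M2}.

\textit{Derivative, $\sigma>0$.} Now $\sigma\partial_\sigma\log\RR$ is a constant multiple of $b$. By \eqref{eq:M},
\[
b\,\partial_b\log\MM=c_0b+1-\sigma\partial_\sigma\log\MM
\]
for some $c_0\in\R$, and $0\le\sigma\partial_\sigma\log\MM\le2$ by \eqref{eq:M1}. Integration gives $|\log\MM-c_0b|\le\log b+C$ for $b\ge1$. This contradicts $\log\MM=-2\log b+O(1)$.

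\textit{Derivative, $\sigma=0$.} We compute $H$. In $\Omega^\sigma$ let $U=-2\sinh(\kappa x)e_1$ and $v=w-e^{\kappa x}e_1$, with $w$ as in \eqref{eq:R}. Both solve the equation, they agree on $\Gamma$, and $v\in H^1(\Omega^\sigma)$ has first mode $(\RR-1)e^{\kappa x}$. Green's formula gives
\[
2\kappa(\RR-1)=\E^\kappa_{\Omega^\sigma}(v)-\int_\Gamma U\partial_nU=\E^\kappa_{\Omega^\sigma}(v),
\]
because $U(U_x+\sigma U_y)$ is odd in $\tilde y$ along $\Gamma$. As $\sigma\to0$, the boundary values $2\sigma^{-1}\sinh(\kappa\sigma\tilde y)e_1$ of $v/\sigma$ converge smoothly to $2\kappa\tilde ye_1$. So, after the shear, $v/\sigma$ converges in $H^1(\Omega^0)$ to the solution with these boundary values. Writing $\tilde ye_1=\sum_mc_me_m$ and separating variables, we get
\[
\RR=1+2\kappa\sigma^2\sum_mc_m^2\sqrt{m^2-1+\kappa^2}+o(\sigma^2).
\]
Thus $H=-\sum_mc_m^2\sqrt{m^2-1+\kappa^2}$, which is strictly decreasing in $\kappa$.
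\end{proof}

\subsection{Convergence to the limit problems}\label{sub:conv}
Let $(T_n)$ be a sequence of triangles with $\alpha_n\to0$, $\rho_n\to0$ and $\beta_n\to\beta_*\in[0,\pi/2]$. We attach to it a scale $\delta_n$, coordinates $(R,t,\omega)$ on the set of triangles, and a limit function $L$.
\begin{enumerate}[(a)]
\item If $\beta_*>0$, let $R$ be the length of the bisector from $\vA$, and set
\[
\delta_n=1,\quad\omega=\cot^2(\beta+\alpha/2),\quad\omega_*=\cot^2\beta_*,\quad L(z,\omega)=\Lambda(z,\sqrt\omega).
\]
\item If $\beta_*=0$, let $R$ be the distance from $\vA$ to the foot of the altitude from $\vC$, and set
\[
\delta_n=\Bigl(\frac{2\tan\beta_n}\pi\Bigr)^{1/3},\quad\omega=\Bigl(\frac{\tan\beta_n}{\tan\beta}\Bigr)^{1/3},\quad\omega_*=1,\quad L(z,\omega)=\omega\Lambda_0(\omega^2z).
\]
\end{enumerate}
In both cases $(R,t,\omega)$ determine the triangle, and the coordinate $\omega_n$ of $T_n$ tends to $\omega_*$. Since $\epsilon_n^3\sim2t_n$, we have
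\[
\chi_n:=2t_n\delta_n^{-3}\to0,\qquad\epsilon_n/\delta_n\to0.
\]

\begin{proposition}\label{prop:radius}
There exist $r>0$ and, for large $n$, holomorphic functions $L_n(z,\theta,\omega)$ on the polydisc $|z|,|\theta|,|\omega-\omega_*|<r$ with the following properties.
\begin{enumerate}[(i)]
\item The function $L$ extends holomorphically to the polydisc, and $L_n(z,\theta,\omega)\to L(z,\omega)$ uniformly.
\item Let $\tilde T_n$ be triangles with coordinates $(\tilde R_n,\tilde t_n,\tilde\omega_n)$, where $\tilde t_n=t_ne^{\theta_n}$, $\theta_n\to0$ and $\tilde\omega_n\to\omega_*$. For every fixed $k$,
\begin{equation}\label{eq:nodes}
\tilde z_{n,k}:=\delta_n^{-2}\log\bigl(\tilde t_n^2\tilde R_n^2\lambda_k(\tilde T_n)\bigr)=(\epsilon_n/\delta_n)^2(\zeta_k+o(1)),
\end{equation}
and for large $n$
\begin{equation}\label{eq:exact}
\tilde z_{n,k}+\chi_ne^{\theta_n}L_n(\tilde z_{n,k},\theta_n,\tilde\omega_n)=\delta_n^{-2}s_k(\tilde t_n).
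\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Put $s=\delta_n^2z$ and $t=t_ne^\theta$. In each case we pull $\fa$ back to a space independent of $(z,\theta,\omega)$, extend it to complex parameters and show that it is coercive. We then set $L_n=\delta_n\ell$ for a suitable zero $\ell$ of $\psi$. The radius $r$ is reduced finitely many times. Since the first mode vanishes in $\Sigma$, we have $\int_\Sigma|u|^2\le\frac14\int_\Sigma|\nabla u|^2$ on $\V$. As $x_0<0$ below, the part of $\fa$ on $\Sigma$ is uniformly bounded and coercive in $H^1(\Sigma)$ for small $|s|$ and $\operatorname{Re}t\ge0$.

\textit{Proof of (i) in case (a).} Let $\sigma=\cot(\beta+\alpha/2)$, $\sigma_*=\cot\beta_*$ and $x_0=-\pi\sigma_*/2-1$. By the law of sines, the side $\vB\vC$ is the curve
\[
x=X(y;t,\sigma)=-t^{-1}\log(\cos t\tilde y+\sigma\sin t\tilde y).
\]
The function $X$ is holomorphic in $(t,\sigma)$ near $(0,\sigma_*)$, and $X(y;0,\sigma)=-\sigma\tilde y$. Pull $T^e=\{x_0<x<X\}$ back to $\Omega^{\sigma_*}\cap\{x>x_0\}$ by the map that preserves $y$, is affine in $x$ and fixes the line $x=x_0$. The coefficients of the resulting form are holomorphic in $(s,t,\sigma)$ near $(0,0,\sigma_*)$. At this point the form is $\E(u)\ge\int|u_x|^2\ge c\int|u|^2$, so it is coercive in $H^1$.

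Therefore $\fa$ is uniformly coercive on the compact set where $|s|,|t|,|\sigma-\sigma_*|\le r$ and $\operatorname{Re}t\ge0$. The operator representing it is strongly continuous there, by dominated convergence, and holomorphic in the interior. So $g$ is continuous on this set and holomorphic in its interior.

For $s=t=0$ we have $\psi=g-(x-x_0)$, which has a simple zero. The implicit function theorem gives a zero of $\psi$ that is holomorphic in $(s,t,g)$ and real for real arguments. We obtain a zero $\ell(s,t,\sigma)$ with the same regularity as $g$. If $\sigma_*=0$, then $g$ and $\ell$ are even in $\sigma$, by the reflection $y\mapsto\pi-y$. Hence $L_n(z,\theta,\omega)=\ell(z,t_ne^\theta,\sqrt\omega)$ is holomorphic in all cases, and it converges uniformly to $\ell(z,0,\sqrt\omega)$.

Finally, let $t=0$, $s<0$ and $\sigma$ be real. The argument of Lemma~\ref{lem:secular}, applied to the scattering solution $\varphi-w$, shows that \eqref{eq:scattering} is a nonzero multiple of $\psi$. Thus $\ell(s,0,\sigma)=\Lambda(s,\sigma)$.

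\textit{Proof of (i) in case (b).} Write $\delta=\delta_n$ and $\tau=\tan\beta_n$, and take $x_0=-1$. By scale invariance we may assume that the altitude from $\vC$ is $\{0\}\times[0,\pi]$. Then $\vA=(-R,0)$ with $R=\pi\cot\pi t$, and since $t=o(\delta^3)$,
\[
\lambda=e^s(tR)^{-2}=1+\delta^2z+O(\delta^4).
\]
We parametrize the part of $T^e$ to the left of the altitude by $K=[-1,0]\times[0,\pi]$, through the map
\[
(x,y)\mapsto\vA+Re^{tx}\bigl(-x\,(\cos ty,\sin ty)+(1+x)(1,y/R)\bigr).
\]
This map agrees with the polar coordinates for $x=-1$ and with the identity for $x=0$, and it sends the horizontal sides of $K$ into $\vA\vB$ and $\vA\vC$. It is holomorphic in $t$ near $0$ and equals the identity up to $O(t)$ in $C^1$, so it is a diffeomorphism for small real $t$. The part of $T^e$ to the right of the altitude is the image of $\Omega_\tau$ under $x\mapsto\omega^3x$. In these coordinates the part of $\fa(u,u)$ on $T^e$ is
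\begin{equation}\label{eq:formb}
\E_K(u)+O(\delta^2)\|u\|^2_{H^1(K)}+\int_{\Omega_\tau}\omega^{-3}|u_x|^2+\omega^3\bigl(|u_y|^2-|u|^2\bigr)-\omega^3(\lambda-1)|u|^2.
\end{equation}

Let $\|u\|_*^2=\E_\Sigma(u)+\E_K(u)+\E_{\Omega_\tau}(u)$, a sum of nonnegative terms, and decompose $u$ on $\Omega_\tau$ as in Lemma~\ref{lem:reduction}. By scaling,
\[
\delta^2\|\phi\|_{L^2}^2+\delta|\phi(0)|^2\le C\int_0^\infty\bigl(|\phi'|^2+\delta^3x|\phi|^2\bigr).
\]
On $K$ we have $\E_K(u)\ge\int|u_1'|^2+\frac34\int|\nabla(u-u_1e_1)|^2$, with $u_1(-1)=[u]$ and $u_1(0)=\phi(0)$. Together with Lemma~\ref{lem:reduction}(i), these inequalities give
\begin{equation}\label{eq:bounds}
\begin{gathered}
\|u\|^2_{L^2(\Omega_\tau)}\le C\delta^{-2}\|u\|_*^2,\qquad|[u]-\phi(0)|\le\|u\|_*,\\
|[u]|^2+\|u\|^2_{H^1(K)}\le C\delta^{-1}\|u\|_*^2.
\end{gathered}
\end{equation}
So \eqref{eq:formb} differs from $\E_K(u)+\E_{\Omega_\tau}(u)$ by at most $C(r+\delta)\|u\|_*^2$. For small $r$ and large $n$, the form $\fa$ is thus uniformly bounded and coercive with respect to $\|\cdot\|_*$. It follows that $g$ is holomorphic on the polydisc, that $\|w\|_*^2\le C/\delta$, and that $|\delta g|\le C$.

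We claim that $\delta g\to\omega G(\omega^2z)$ locally uniformly. By Vitali's theorem it suffices to consider real parameters. Replacing $(\tau,\delta,z)$ by $(\omega^{-3}\tau,\delta/\omega,\omega^2z)$, we may also take $\omega=1$. Then, over real functions,
\[
g=\max_{u\in\V}\bigl(2[u]-\fa(u,u)\bigr),\qquad G(z)=\max_f\Bigl(2f(0)-\int_0^\infty f'^2+(\xi-z)f^2\,d\xi\Bigr),
\]
the second maximum being attained at $f=-\Ai(\cdot-z)/\Ai'(-z)$. Given $f$ with bounded support, take $u=0$ on $\Sigma$, $u=\delta^{-1}f(0)e_1$ on $K$ and $u=\delta^{-1}f(\delta x)\mathsf e_x$ on $\Omega_\tau$. By \eqref{eq:formb}, Lemma~\ref{lem:reduction}(ii) and density, $\liminf\delta g\ge G(z)$. Conversely, apply \eqref{eq:formb}, \eqref{eq:bounds} and Lemma~\ref{lem:reduction}(i) to the maximizer $w$. Since $\|w\|_*^2\le C/\delta$, we get
\[
g\le2\phi(0)-\int_0^\infty\bigl(\phi'^2+(\delta^3x-\delta^2z)\phi^2\bigr)+O(\delta^{-1/2})\le\delta^{-1}G(z)+O(\delta^{-1/2}).
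\]
This proves the claim.

The function $\Psi(\xi)=\delta\psi(\xi/\delta)$ satisfies
\[
\Psi''=\delta^{-2}\bigl(1-e^{\delta^2z+2t\xi/\delta}\bigr)\Psi,\qquad\Psi(-\delta)=\delta g,\qquad\Psi'(-\delta)=-1.
\]
The coefficient tends to $-z$, because $t=o(\delta^3)$. Hence, locally uniformly in $\xi\in\C$ and in the parameters,
\[
\Psi(\xi)\to\omega G(\omega^2z)\cos(\sqrt z\,\xi)-\frac{\sin(\sqrt z\,\xi)}{\sqrt z}.
\]
At $(z,\omega)=(0,1)$ the limit is $G(0)-\xi$. By Rouch\'e's theorem, for small $r$ and large $n$ the function $\Psi$ has exactly one zero $L_n$ in the disc $|\xi-G(0)|<1$. This zero is holomorphic in the parameters, is real when they are real, and converges uniformly to $\omega\Lambda_0(\omega^2z)$.

\textit{Proof of (ii).} In both cases $tR=(h/\pi)(1+O(t))$ for the triangles $\tilde T_n$. Their parameters \eqref{eq:epsrho} satisfy $\tilde\epsilon_n\sim\epsilon_n$ and $\tilde\rho_n\to0$. So \eqref{eq:nodes} follows from \eqref{eq:leading}, and in particular $\tilde z_{n,k}\to0$. Lemma~\ref{lem:secular} now gives \eqref{eq:exact} with $s_j$ in place of $s_k$, for some $j=j(n)$. As $\chi_n\sim(\epsilon_n/\delta_n)^3$, it follows that $s_j(\tilde t_n)=\epsilon_n^2(\zeta_k+o(1))$. Since $s_j$ increases with $j$, comparison with \eqref{eq:sk} for the indices adjacent to $k$ shows that $j=k$ for large $n$.
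\end{proof}

\section{Proof of the stability estimate}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Suppose that the theorem is false. Then for every $n$ there are triangles $T_n,T_n'$ that violate \eqref{eq:main} with $N=M=C=n$. Set $d_n=d(T_n,T_n')>0$ and $\upsilon_n=\min(\alpha_n,\alpha_n')\,d_n/n$, so that $\upsilon_n\to0$. We call a sequence \emph{negligible} if it is $O(\upsilon_n^m)$ for every $m$. By construction,
\begin{equation}\label{eq:negl}
\log\lambda_k(T_n)-\log\lambda_k(T_n')\ \text{ is negligible for every fixed $k$.}
\end{equation}
A negligible sequence remains so after taking its square root or dividing it by a fixed power of $\alpha_n$. Neither $d_n$ nor $\alpha_n$ is negligible, and this is what we shall contradict. We pass to subsequences freely, and we may dilate $T_n$ and $T_n'$ by a common factor.

\textit{Step 1: both triangles degenerate.} Suppose that $\alpha_n$ and $\alpha_n'$ are bounded below, and normalize $T_n$ to have unit diameter. By \eqref{eq:negl} with $k=1$, all the triangles lie in a compact set. Then $d_n$ is negligible by Proposition~\ref{prop:compact}, which is false. So one of the two angles tends to zero. By \eqref{eq:leading} and \eqref{eq:negl}, $\lambda_2/\lambda_1\to1$ for both sequences. This ratio is a continuous function of the angles and is larger than $1$, so both $\alpha_n$ and $\alpha_n'$ tend to zero.

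\textit{Step 2: the leading orders agree.} We may assume that $\rho_n\to\rho_*$, $\rho_n'\to\rho_*'$ and $h_n=\pi$. Up to congruence,
\[
T_n=T(\epsilon_n;\rho_n,1),\qquad T_n'=(1+\epsilon_n^2a_n)^{-1/2}\,T(\epsilon_n;P_n,Q_n),
\]
where $1+\epsilon_n^2a_n=(\pi/h_n')^2$, $Q_n=(\epsilon_n/\epsilon_n')^3$ and $P_n=\rho_n'Q_n\le Q_n$. Compare \eqref{eq:leading} for the two sequences, using \eqref{eq:negl}. The first eigenvalue gives $h_n'\to\pi$, and the gap $\lambda_2-\lambda_1$ shows that $\epsilon_n'/\epsilon_n$ has a finite positive limit. Thus $(P_n,Q_n)\to(P_*,Q_*)$ with $Q_*>0$. Moreover,
\begin{equation}\label{eq:Fnk}
\epsilon_n^{-2}\bigl(\lambda_k(T_n')-1\bigr)=a_n+(1+\epsilon_n^2a_n)\,m_k(\epsilon_n;P_n,Q_n).
\end{equation}
By Proposition~\ref{prop:leading}, $a_n$ has a limit $a_*$, and $\mu_k(\rho_*,1)=a_*+\mu_k(P_*,Q_*)$ for all $k$. Lemma~\ref{lem:airy}(i) gives $(a_*,P_*,Q_*)=(0,\rho_*,1)$. In particular, $\alpha_n'/\alpha_n\to1$ and $\rho_*'=\rho_*$.

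\textit{Step 3: the case $\rho_*>0$.} Regard the right hand side of \eqref{eq:Fnk} as a function $F_{n,k}(a,S,\Pi)$. By Lemma~\ref{lem:holo}, on a neighbourhood of $p_*=(0,1+\rho_*,\rho_*)$ independent of $n$, it is holomorphic and converges uniformly to $F_k=a+\mu_k$. The points
\[
p_n=(0,1+\rho_n,\rho_n),\qquad p_n'=(a_n,P_n+Q_n,P_nQ_n)
\]
tend to $p_*$. With $w_n=p_n'-p_n$ we therefore have
\[
\epsilon_n^{-2}\bigl(\lambda_k(T_n')-\lambda_k(T_n)\bigr)=F_{n,k}(p_n')-F_{n,k}(p_n)=dF_k(p_*)\,w_n+o(|w_n|).
\]
The left hand side is negligible. By Lemmas~\ref{lem:airy}(ii) and~\ref{lem:finite}, so is $w_n$. The ordered real roots of a monic quadratic polynomial are locally $\frac12$-H\"older functions of its coefficients. Hence $d_n\le C|w_n|^{1/2}$ is negligible, a contradiction.

\textit{Step 4: the case $\rho_*=0$; two exact equations.} By symmetry we may assume that $\beta_n\le\beta_n'$, with limits $\beta_*\le\beta_*'$. If $\beta_*=0$, we also assume that $\tan\beta_n/\tan\beta_n'\to p^3$, with $p\in[0,1]$. We use the notation of Section~\ref{sub:conv} for the sequence $(T_n)$, and write $t_n'=t_ne^{\theta_n}$, so that $\theta_n\to0$. There are two possibilities.

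\begin{itemize}
\item \emph{The shapes merge:} either $\beta_*=\beta_*'>0$, or $\beta_*=0$ and $p=1$. Let $(R_n',t_n',\omega_n')$ be the coordinates of $T_n'$ attached to $(T_n)$, so that $\omega_n'\to\omega_*$. Set
\[
L_n^\sharp(z)=L_n(z,\theta_n,\omega_n'),\qquad b_n=\omega_n'-\omega_n,\qquad H=\partial_\omega L(\cdot,\omega_*).
\]
\item \emph{The shapes stay apart:} all other cases. Apply Proposition~\ref{prop:radius} to the sequence $(T_n')$, with its own $\delta_n'$, $R_n'$, $\omega_n'$ and $L_n'$. For large $n$ we have $\delta_n\le\delta_n'$. Set
\[
L_n^\sharp(z)=\frac{\delta_n}{\delta_n'}L_n'\Bigl(\frac{\delta_n^2}{\delta_n'^2}z,0,\omega_n'\Bigr),\qquad b_n=1,\qquad H=\lim_nL_n^\sharp-L(\cdot,\omega_*).
\]
Explicitly, $H=\Lambda(\cdot,\cot\beta_*')-\Lambda(\cdot,\cot\beta_*)$ if $\beta_*>0$, and $H(z)=p\Lambda_0(p^2z)-\Lambda_0(z)$ if $\beta_*=0$.
\end{itemize}
Define
\[
z_{n,k}=\delta_n^{-2}\log\bigl(t_n^2R_n^2\lambda_k(T_n)\bigr),\qquad z_{n,k}^\sharp=\delta_n^{-2}\log\bigl(t_n'^2R_n'^2\lambda_k(T_n')\bigr).
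\]
In both situations, Proposition~\ref{prop:radius}(ii) shows that these numbers tend to zero for fixed $k$, and that for large $n$
\begin{equation}\label{eq:two}
\begin{aligned}
z_{n,k}+\chi_nL_n(z_{n,k},0,\omega_n)&=\delta_n^{-2}s_k(t_n),\\
z_{n,k}^\sharp+\chi_ne^{\theta_n}L_n^\sharp(z_{n,k}^\sharp)&=\delta_n^{-2}s_k(t_n').
\end{aligned}
\end{equation}
Let $\eta_n=2\delta_n^{-2}\log\bigl(t_n'R_n'/(t_nR_n)\bigr)$. By \eqref{eq:negl}, $z_{n,k}^\sharp-z_{n,k}-\eta_n$ is negligible, and in particular $\eta_n\to0$. By Proposition~\ref{prop:radius}(i) and Cauchy's estimates, uniformly on a fixed small disc $|z|\le r_0$,
\begin{equation}\label{eq:Ldiff}
e^{\theta_n}L_n^\sharp(z+\eta_n)-L_n(z,0,\omega_n)=b_n\bigl(H(z)+o(1)\bigr)+O(|\theta_n|+|\eta_n|).
\end{equation}

\textit{Step 5: elimination of the Bessel zeros.} By \eqref{eq:watson}, each of the functions $Y(u)=\delta_n^{-2}s_k(t_ne^u)$ solves
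\[
Y'=2\delta_n^{-2}\bigl(1-I_{t_ne^u}(\delta_n^2Y)\bigr).
\]
Since $I_t=I_0+O(t^2)$ and $t_n=o(\delta_n)$, by \eqref{eq:I0} the right hand side converges, uniformly for real $|u|\le1$ and complex $|Y|\le1$, to
\[
W(Y)=2(1-I_0(Y))\ \text{ if }\beta_*>0,\qquad W(Y)=\tfrac23Y\ \text{ if }\beta_*=0.
\]
Let $\Phi_n$ be the flow of this equation from $u=0$ to $u=\theta_n$. It is holomorphic for $|z|\le1/2$, and there $\Phi_n(z)=z+\theta_n(W(z)+o(1))$ uniformly. For fixed $k$ and large $n$, it maps the first right hand side in \eqref{eq:two} to the second. Consider the holomorphic function
\[
\Xi_n(z)=z+\eta_n+\chi_ne^{\theta_n}L_n^\sharp(z+\eta_n)-\Phi_n\bigl(z+\chi_nL_n(z,0,\omega_n)\bigr),
\]
which does not depend on $k$. The functions $L_n^\sharp$ are uniformly Lipschitz near $0$, so \eqref{eq:two} shows that $\Xi_n(z_{n,k})$ is negligible for every fixed $k$. On the other hand, by \eqref{eq:Ldiff} and $\chi_n\to0$, uniformly for $|z|\le r_0$,
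\begin{equation}\label{eq:Xi}
\Xi_n(z)=\eta_n-\theta_nW(z)+\chi_nb_nH(z)+o(|w_n|),\qquad w_n=(\eta_n,\theta_n,\chi_nb_n).
\end{equation}

\textit{Step 6: finitely many measurements.} The functions $1$, $W$ and $H$ are linearly independent. If $\beta_*>0$, this is Lemma~\ref{lem:strip}. If $\beta_*=0$, write $\Lambda_0=\sum c_jz^j$. The Taylor coefficients of $H$ are then $(2j+1)c_j$, or $(p^{2j+1}-1)c_j$ with $p<1$, so $H$ is not affine by Lemma~\ref{lem:barrier}.

Let $q_k(w)$ be the coefficient of $z^{k-1}$ in $w^{(1)}-w^{(2)}W(z)+w^{(3)}H(z)$. By the independence just proved, the $q_k$ have trivial common kernel. As measurements we take the divided differences
\[
y_{n,k}=\frac1{2\pi i}\int_{|z|=r_0}\frac{\Xi_n(z)\,dz}{\prod_{j\le k}(z-z_{n,j})}=\sum_{j\le k}\frac{\Xi_n(z_{n,j})}{\prod_{m\le k,\,m\ne j}(z_{n,j}-z_{n,m})}.
\]
Since $z_{n,j}\to0$, the integral and \eqref{eq:Xi} give $y_{n,k}=q_k(w_n)+o(|w_n|)$. By \eqref{eq:nodes}, the first $k$ nodes are at mutual distance at least $c(\epsilon_n/\delta_n)^2\ge c\,\alpha_n$, so the sum shows that $y_{n,k}$ is negligible. By Lemma~\ref{lem:finite}, $w_n$ is negligible.

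If the shapes stay apart, then $|w_n|\ge\chi_n\ge c\,\alpha_n$, a contradiction. If they merge, then $\eta_n$, $\theta_n$ and $\omega_n'-\omega_n$ are negligible. Hence so are $\alpha_n'-\alpha_n$, $\beta_n'-\beta_n$ and $\log(R_n'/R_n)=\delta_n^2\eta_n/2-\theta_n$. By the law of sines, the functions $\log(l_i/R)$ have derivatives $O(1/\alpha)$ with respect to $\alpha$ and $\beta$. So $d_n$ is negligible, and this last contradiction completes the proof.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
We have shown that a fixed number of Dirichlet eigenvalues determines every triangle, with H\"older stability. For thin triangles, the proof combines uniqueness and linearized uniqueness for the limit problems with a passage from full data to finitely many measurements. Several questions remain.
\begin{itemize}
\item The constants $N$, $M$ and $C$ come from compactness arguments. An explicit value of $N$, and in particular the value $3$ conjectured in \cite{AF}, would also require an effective version of Proposition~\ref{prop:compact}.
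\item The low Neumann eigenfunctions of a thin triangle do not concentrate near the altitude, so the Neumann problem leads to different limit problems and is not covered here.
\item The same scheme could be tried for other finite-dimensional classes that are determined by their full spectrum, such as parallelograms.
\end{itemize}

\appendix

\section{Compact sets of triangles}\label{sec:app}
We prove Proposition~\ref{prop:compact} by an analyticity argument of the kind used in \cite{CD,BC}. The input is the theorem that two triangles with the same Dirichlet spectrum are congruent \cite{Du,GM}.

By enlarging $\mathcal K$ we may assume that it is semialgebraic. An affine map turns the Laplacian of $T$ into a self-adjoint operator on a fixed triangle, whose form depends analytically on the side lengths. Fix $(T_0,T_0')\in\mathcal K^2$. We claim that, for some $N$, all pairs near $(T_0,T_0')$ with the same first $N$ eigenvalues are congruent. If $T_0$ and $T_0'$ are not isospectral, this follows from the continuity of the eigenvalues.

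Suppose that they are isospectral. For each eigenvalue of $T_0$, let $J$ be the set of its indices. By analytic perturbation theory, the coefficients of the polynomial
\[
\prod_{k\in J}(X-\lambda_k(T))-\prod_{k\in J}(X-\lambda_k(T'))
\]
are analytic germs at $(T_0,T_0')$. The ring of germs is Noetherian, so the ideal generated by all these coefficients is generated by finitely many of them, which involve only indices $k\le N$. Let $Z$ be the common zero set of these generators.

If noncongruent pairs in $Z$ accumulated at $(T_0,T_0')$, the curve selection lemma would give an analytic curve $(T_u,T_u')$, $|u|<1$, consisting for $u>0$ of noncongruent pairs in $Z$. The eigenvalues of $T_u$, and those of $T_u'$, can be labelled as analytic functions on $(-1,1)$ \cite[Chapter~VII, \S\S3--4]{Ka}. Every germ in the ideal vanishes along the curve near $u=0$. So the branches of $T_u$ and $T_u'$ that start from a given eigenvalue coincide up to order for small $u$, and hence for all $u$. Then $T_u$ and $T_u'$ are isospectral and thus congruent, a contradiction. This proves the claim, and by compactness one $N$ works on all of $\mathcal K^2$.

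Finally, each $\lambda_k$ is continuous and subanalytic, being locally an ordered root of a monic polynomial with analytic coefficients. The \L ojasiewicz inequality \cite[Theorem~6.4]{BM} states that if $f_1$ and $f_2$ are continuous subanalytic functions on a compact subanalytic set, and $f_2$ vanishes wherever $f_1$ does, then $|f_2|^M\le C|f_1|$ for some $M$ and $C$. We apply it on $\mathcal K^2$ with $f_1=\max_{k\le N}|\lambda_k(T)-\lambda_k(T')|$ and $f_2=d(T,T')$. \qed

\end{document}
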